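# Holomorphic fibre integration on supermoduli spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak M$ be a connected component of the moduli space of super Riemann surfaces of genus $g$, with any number of Neveu–Schwarz and Ramond punctures. We prove that $\mathfrak M$ is projected if and only if it is split, if and only if $g\leqslant1$, or $g=2$ and there are no punctures. In particular, supermoduli space is not projected in any genus $g\geqslant3$, for either parity. This settles the cases left open by Donagi and Witten.

In the non-projected cases we prove more: no holomorphic differential operator $I$ from Berezinians to volume forms on the reduced space $M$ satisfies the Fubini formula $\int_{\mathfrak M}\omega=\int_M I\omega$. This remains true on the Torelli cover and on finite unramified covers.

## 1. Introduction

Let $\mathcal X$ be a supermanifold with reduced manifold $X$. It is called *projected* if the inclusion $X\to\mathcal X$ has a left inverse $\pi$, and *split* if its structure sheaf is the exterior algebra of a vector bundle on $X$. A projection is a fibre bundle with purely odd fibres. Integration along these fibres turns Berezinians into ordinary volume forms, and
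$$\int_{\mathcal X}\omega=\int_X\pi_!(\omega)\qquad\text{for all compactly supported }\omega .\tag{1.1}$$

Every smooth supermanifold is split, so in the smooth category such a reduction is always available. In the holomorphic category, there are obstructions.

The best known instance of this problem is the moduli space $\mathfrak M_{g,n,2r}$ of super Riemann surfaces of genus $g$ with $n$ Neveu–Schwarz and $2r$ Ramond punctures. Donagi and Witten [DW] proved that the unpunctured space is not projected for $g\geqslant5$, and left the cases $g=3,4$ open.

We decide the question for all $g,n,r$ and all components (Theorem 5.3). A component is split if $g\leqslant1$ or $(g,n,r)=(2,0,0)$. In every other case it is not projected, and (1.1) cannot be achieved with any holomorphic differential operator in place of $\pi_!$. For general supermanifolds, the last assertion is strictly stronger than non-projectedness (Example 2.5). Fixing a homology basis or passing to a finite unramified cover does not help (Corollary 5.4).

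Fibre integration is treated by Alldridge and Hilgert [AH, §5] as a local operation on Berezinians which obeys a Fubini formula. We take this formula as a definition and discard the fibration. By transposition, a fibre integration becomes a differential operator lifting functions from $X$ to $\mathcal X$ (Proposition 2.4). We study such operators near the boundary divisor at which a surface of genus two splits off. This divisor is swept out by compact curves on which its normal bundle is negative. A lifting therefore extends meromorphically across it (Lemma 4.1). The two odd moduli of genus two exclude poles, and they force the lifting to restrict to the divisor (Proposition 4.2). On the divisor, it is obstructed by the Kodaira–Spencer class (Proposition 3.3).

The problem comes from superstring perturbation theory, where amplitudes are Berezin integrals over supermoduli. The two-loop computation of D'Hoker and Phong [DP] rests on a holomorphic projection, defined by the super period matrix. In genus three, that projection acquires poles [W2]. Our theorem shows that no other choice avoids singularities.

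Besides the result quoted above, Donagi and Witten treated the even component of $\mathfrak M_{g,1,0}$ for $g\geqslant2$, and further cases with $1\leqslant n\leqslant g-1$. Their argument for one puncture is the model for Proposition 3.3. Donagi and Ott [DO] treated Ramond punctures when $g$ is large compared with $r$. These works reach higher genus by means of compact families of branched covers, which is the source of their numerical restrictions. Felder, Kazhdan and Polishchuk [FKP2] showed that the *compactified* space of genus two is not projected. We also recall an announcement by Donagi and Noja concerning genus four. We have not been able to consult it, and claim no priority for non-projectedness in that case. To our knowledge, the case of genus three, the complete classification, and the statements on fibre integration and on the Torelli cover are new.

We use the following conventions. Supermanifolds are complex analytic and are denoted $\mathcal X,\mathcal Y,\dots$, with reduced manifolds $X,Y,\dots$. We write $\mathcal J$ for the ideal generated by the odd functions, and $F=F_{\mathcal X}=\mathcal J/\mathcal J^2$, a vector bundle on $X$. The tangent and canonical bundles of $X$ are $T_X$ and $K_X$. Differential operators are holomorphic and locally of finite order. On a connected manifold, a non-zero differential operator $V\to V'$ between vector bundles has a finite order $m$, by the identity theorem. Its *symbol* is a non-zero section of $S^mT_X\otimes V^*\otimes V'$. On a Deligne–Mumford superstack, sheaves and their morphisms are taken on the étale site. Thus projections and fibre integrations pull back along étale maps.

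## 2. Fibre integration and liftings

In this section, we define holomorphic fibre integration without reference to a projection, and pass to its transpose.

### 2.1. The Fubini formula

**2.1.** Let $\mathcal X$ have dimension $d|q$. In a chart $(z,\theta)$, a section of the Berezinian bundle $\operatorname{Ber}(\mathcal X)$ has the form $D(z,\theta)\sum_A\theta^Af_A(z)$, where $A$ runs through the subsets of $[q]=\{1,\dots,q\}$. A *test Berezinian* in this chart is an expression
$$\omega=D(z,\theta)\sum\nolimits_A\theta^Af_A(z,\bar z)\otimes d\bar z ,$$
where the $f_A$ are smooth and compactly supported, and $d\bar z=d\bar z_1\cdots d\bar z_d$. Under a change of chart, $\bar z$ is transformed by the conjugate of the reduced transition map, and nilpotent shifts of $z$ act by Taylor expansion. By Berezin's change of variables formula (see [DM]), the integral
$$\int_{\mathcal X}\omega=\int_Xf_{[q]}\,dz\,d\bar z$$
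does not depend on the chart.

A morphism of sheaves $I:\operatorname{Ber}(\mathcal X)\to K_X$ is a *differential operator* if in charts
$$I\Bigl(D(z,\theta)\sum\nolimits_A\theta^Af_A\Bigr)=\Bigl(\sum\nolimits_AR_Af_A\Bigr)dz\tag{2.1}$$
for differential operators $R_A=R_A(z,\partial_z)$. The same formula defines $I$ on test Berezinians. This extension is independent of the chart, because an identity between holomorphic differential operators holds on smooth functions as soon as it holds on holomorphic ones.

**Definition 2.2.** A *holomorphic fibre integration* on $\mathcal X$ is a differential operator $I:\operatorname{Ber}(\mathcal X)\to K_X$ such that
$$\int_{\mathcal X}\omega=\int_XI\omega\qquad\text{for all test Berezinians }\omega.\tag{2.2}$$

A projection $\pi$ defines one, namely the map $\pi_!$ of [AH, §5.1], up to the sign convention. In a chart whose even coordinates are pulled back by $\pi$, it sends $D(z,\theta)\sum_A\theta^Af_A$ to $f_{[q]}\,dz$.

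### 2.2. Liftings

Let $\mathcal A_{\mathcal X}$ be the even part of $\mathcal O_{\mathcal X}/\mathcal J^3$. It is functorial in $\mathcal X$, and it is a square-zero extension
$$0\to\Lambda^2F\to\mathcal A_{\mathcal X}\to\mathcal O_X\to0 .$$
Each chart $(z_i,\theta_i)$ gives a local multiplicative section $\sigma_i:h\mapsto h(z_i)$. The differences $\sigma_i-\sigma_j$ are derivations $\mathcal O_X\to\Lambda^2F$.

**Definition 2.3.** A *lifting* on $\mathcal X$ is a linear morphism of sheaves $\sigma:\mathcal O_X\to\mathcal A_{\mathcal X}$ such that $\sigma(1)=1$ and, in each chart,
$$\sigma=\sigma_i\circ Q+P_i\tag{2.3}$$
for differential operators $Q:\mathcal O_X\to\mathcal O_X$ and $P_i:\mathcal O_X\to\Lambda^2F$.

The operator $Q$ is globally defined, and we call it the *reduction* of $\sigma$. We have $Q(1)=1$, $P_i(1)=0$, and
$$P_j-P_i=(\sigma_i-\sigma_j)\circ Q .\tag{2.4}$$
By (2.4) and the identity theorem, the orders of the $P_i$ are bounded if $X$ is connected.

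**Proposition 2.4.** *If $\mathcal X$ has a holomorphic fibre integration, then it has a lifting.*

*Proof.* Let $h$ be a local holomorphic function on $X$. We claim that there is a unique holomorphic superfunction $\tilde\sigma(h)$ on the same open set such that
$$\int_{\mathcal X}\omega\cdot\tilde\sigma(h)=\int_X(I\omega)\cdot h\tag{2.5}$$
for all test Berezinians $\omega$ supported there. Uniqueness holds because the Berezin integral pairs test Berezinians and superfunctions non-degenerately. Hence it suffices to prove existence in a chart. Let $A^c=[q]\setminus A$, and define signs by $\theta^A\theta^{A^c}=\varepsilon_A\theta^{[q]}$. Integration by parts in (2.1) shows that
$$\tilde\sigma(h)=\sum\nolimits_A\varepsilon_A\,\theta^{A^c}R_A^t(h)$$
satisfies (2.5), where $R_A^t$ is the formal transpose of $R_A$. The Fubini formula (2.2) says precisely that $\tilde\sigma(1)=1$. The even part of $\tilde\sigma$, taken modulo $\mathcal J^3$, is therefore a lifting. ∎

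**Example 2.5.** The super conic is glued from two copies of $\mathbb C^{1|2}$ by
$$w=z^{-1}+z^{-3}\theta_1\theta_2,\qquad\psi_a=z^{-2}\theta_a .$$
It is a standard example of a non-projected supermanifold: the cocycle $z^{-1}\theta_1\theta_2\partial_z$ generates $H^1(\mathbb P^1,T\otimes\Lambda^2F)=H^1(\mathbb P^1,\mathcal O(-2))$. However, if $h(z)=k(1/z)$, then the chain rule gives
$$h(z)+\tfrac12\theta_1\theta_2\,h''(z)=k(w)+\tfrac12\psi_1\psi_2\,k''(w).$$
Reading (2.5) backwards, we obtain a holomorphic fibre integration, given in the first chart by $I\omega=(f_{12}+\frac12f_\varnothing'')\,dz$.

**Lemma 2.6.** *Let $\sigma$ be a lifting on a connected supermanifold $\mathcal X$, and $\mathcal Z$ a closed subsupermanifold. Let $\mathcal I\subset\mathcal O_X$ be the ideal of $Z$, let $\varrho:\mathcal A_{\mathcal X}\to\mathcal A_{\mathcal Z}$ be the restriction, and put $\delta_{\mathcal Z}=\varrho\circ\sigma|_{\mathcal I}$.*

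1. *If $\delta_{\mathcal Z}=0$, then $\varrho\circ\sigma$ induces a lifting on $\mathcal Z$.*
2. *If $\delta_{\mathcal Z}\neq0$, then for some $j\geqslant1$ it induces a non-zero map $\bar\delta:\mathcal I^j/\mathcal I^{j+1}\to\mathcal A_{\mathcal Z}$. The composite of $\bar\delta$ with $\mathcal A_{\mathcal Z}\to\mathcal O_Z$ is a differential operator on $Z$. If this composite vanishes, then $\bar\delta$ is a differential operator with values in $\Lambda^2F_{\mathcal Z}$.*

*Proof.* Use charts $(z,y,\theta,\xi)$ in which $\mathcal Z$ is defined by $y=0$ and $\xi=0$, where the $y$ are even and the $\xi$ are odd. For each multi-index $\alpha$, the two components of $\varrho\sigma(y^\alpha h(z))$ with respect to (2.3) are differential operators applied to $h$. Taking $\alpha=0$ proves (1).

Since the orders of $Q$ and the $P_i$ are bounded, $\delta_{\mathcal Z}$ annihilates a power of $\mathcal I$. For (2), let $j$ be maximal such that $\delta_{\mathcal Z}(\mathcal I^j)\ne0$, and take $|\alpha|=j$. ∎

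## 3. Super Riemann surfaces of genus two

### 3.1. The odd Kodaira–Spencer class

**3.1.** We recall some facts from [LR, DW]. A *family of super Riemann surfaces* is a proper submersion $p:\mathcal Y\to\mathcal S$ with connected fibres of dimension $1|1$, together with a relative distribution which is generated by $\partial_\theta+\theta\partial_z$ in suitable relative coordinates $(z,\theta)$.

Fix $s\in S$, and let $C\subset Y$ be the reduced fibre. Let $E$ be the odd cotangent space of $\mathcal S$ at $s$, with a basis of odd coordinates $\eta_b$. Modulo the even coordinates of $\mathcal S$ centred at $s$ and the products $\eta_a\eta_b$, the transition functions are
$$z_i=f_{ij}(z_j)+\theta_j\,g_{ij}(z_j)\,\psi_{ij}(z_j),\qquad\theta_i=g_{ij}(z_j)\,\theta_j+\psi_{ij}(z_j).\tag{3.1}$$
Here $g_{ij}^2=f_{ij}'$, and $\psi_{ij}$ is linear in the $\eta_b$. The classes of the $\theta_i$ are thus local frames of a line bundle $L$ on $C$, and $\theta_i^{\otimes2}\mapsto dz_i$ identifies $L^2$ with $K_C$. There is an exact sequence
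$$0\to E\otimes\mathcal O_C\to F_{\mathcal Y}|_C\to L\to0 .\tag{3.2}$$
Its class $\kappa\in H^1(C,L^{-1})\otimes E$ is represented by the homomorphisms $\theta_i\mapsto\psi_{ij}$. As a map $E^*\to H^1(C,L^{-1})$, it is the *odd Kodaira–Spencer map*. The *even* one, $T_sS\to H^1(C,T_C)$, is the Kodaira–Spencer map of the reduced family.

Every super Riemann surface of genus at least two is a fibre of a *Kuranishi family*, for which both maps are bijective at every point of the base. The total space of a Kuranishi family is étale over $\mathfrak M_{g,1,0}$, since a Neveu–Schwarz puncture is just a section.

In the remainder of this section, the genus is two, so that $\deg L=1$. We call a vector bundle on $C$ *negatively filtered* if it has a filtration by subbundles whose successive quotients are line bundles of negative degree.

**Lemma 3.2.** *Assume that $\kappa$ is surjective, and write $F=F_{\mathcal Y}|_C$.*

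1. *We have $H^0(C,\Lambda^2F)=\Lambda^2E$.*
2. *If $V$ is negatively filtered, then $H^0(C,V)=0$ and $H^0(C,V\otimes\Lambda^2F)=0$.*

*Proof.* Let $B$ be a line bundle on $C$ which is either trivial or of negative degree. From (3.2), we obtain the exact sequence
$$0\to B\otimes\Lambda^2E\to B\otimes\Lambda^2F\to B\otimes L\otimes E\to0 .$$
We claim that the connecting map
$$\partial:H^0(C,B\otimes L)\otimes E\to H^1(C,B)\otimes\Lambda^2E$$
is injective.

We may assume that $B\otimes L$ has a section $a\neq0$. Then $B$ is trivial or of degree $-1$, and in both cases $\dim H^1(C,B)=2$. Since $\deg(B\otimes L)\leqslant1$ and $C$ is not rational, $a$ spans $H^0(C,B\otimes L)$.

The map $a:L^{-1}\to B$ is injective with torsion cokernel, so it is surjective on $H^1$. Hence $a\kappa:E^*\to H^1(C,B)$ is surjective. We may therefore write $a\kappa=c_1\otimes\zeta_1+c_2\otimes\zeta_2$, where $c_1,c_2$ is a basis of $H^1(C,B)$ and $\zeta_1,\zeta_2\in E$ are linearly independent. For $\eta\in E$,
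$$\partial(a\otimes\eta)=\pm\bigl(c_1\otimes\zeta_1\wedge\eta+c_2\otimes\zeta_2\wedge\eta\bigr).$$
If this vanishes, then $\eta$ is a multiple of both $\zeta_1$ and $\zeta_2$, so $\eta=0$. The claim follows.

Thus $H^0(C,B\otimes\Lambda^2F)=H^0(C,B)\otimes\Lambda^2E$. For trivial $B$, this is (1). For $\deg B<0$, it gives (2) by induction on the rank of $V$. ∎

### 3.2. The universal curve

For projections and even spin structures, the following proposition is due to Donagi and Witten [DW].

**Proposition 3.3.** *Let $p:\mathcal Y\to\mathcal S$ be a Kuranishi family of genus two, of either parity, and $C$ a reduced fibre. Then no open neighbourhood of $C$ in $\mathcal Y$ has a lifting.*

*Proof.* Suppose the contrary. Since $p$ is proper, we may shrink $S$ to a ball around $s=p(C)$ and assume that $\sigma$ is a lifting on all of $\mathcal Y$.

*Step 1: the reduction $Q$ of $\sigma$ is the identity.* Put $V=T_sS\cong H^1(C,T_C)$. The extension
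$$0\to T_C\to T_Y|_C\to V\otimes\mathcal O_C\to0$$
has the identity of $V$ as its class. For $m\geqslant1$, the bundle $S^mT_Y|_C$ is filtered with quotients $T_C^{\,i}\otimes S^{m-i}V$, $0\leqslant i\leqslant m$. The connecting map between the quotients $i=0$ and $i=1$,
$$S^mV\to H^1(C,T_C)\otimes S^{m-1}V=V\otimes S^{m-1}V,$$
is the polarisation map, which is injective. So any section of $S^mT_Y|_C$ maps to zero in $S^mV$. It then lies in a negatively filtered subbundle, and vanishes.

The same applies to every fibre, so $H^0(Y,S^mT_Y)=0$ for all $m\geqslant1$. Hence $Q$ has order zero, and $Q(1)=1$ gives $Q=\mathrm{id}$.

*Step 2: restriction to an odd line.* Let $\mathcal Z\subset\mathcal Y$ be defined by the vanishing of the even coordinates of $\mathcal S$. Let $\Sigma\subset\mathcal Z$ be defined by the vanishing of $\eta_2$, and put $\eta=\eta_1$. Both supermanifolds have the reduced space $C$, whose ideal in $\mathcal O_Y$ we denote by $\mathcal I$. We have $F_{\mathcal Z}=F_{\mathcal Y}|_C$, and $\theta_i\eta\mapsto\theta_i$ identifies $\Lambda^2F_\Sigma$ with $L$. By Step 1, the maps $\delta_{\mathcal Z}$ and $\delta_\Sigma$ of Lemma 2.6 take values in $\Lambda^2F_{\mathcal Z}$ and $L$, respectively.

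Let $\mathfrak m\subset\mathcal O_{S,s}$ be the maximal ideal, and $u\in\mathfrak m$. Then $p^*u$ is a section of $\mathcal I$ on a neighbourhood of the whole curve $C$. By Lemma 3.2(1),
$$\delta_{\mathcal Z}(p^*u)\in H^0(C,\Lambda^2F_{\mathcal Z})=\mathbb C\,\eta_1\eta_2 .$$
Restricting to $\Sigma$, we find
$$\delta_\Sigma(p^*u)=0\qquad\text{for all }u\in\mathfrak m.\tag{3.3}$$

If $\delta_\Sigma\neq0$, then by Lemma 2.6, it induces a non-zero differential operator
$$\bar\delta:\mathcal I^j/\mathcal I^{j+1}=\mathcal O_C\otimes\mathfrak m^j/\mathfrak m^{j+1}\to L$$
for some $j\geqslant1$. Since $\deg(T_C^m\otimes L)=1-2m<0$ for $m\geqslant1$, this operator has order zero, so it is $\mathcal O_C$-linear. By (3.3), it annihilates a set of generators, which is absurd. Hence $\delta_\Sigma=0$, and $\sigma$ induces a lifting on $\Sigma$ whose reduction is the identity.

*Step 3: the obstruction.* On $\Sigma$, write $\psi_{ij}=k_{ij}\eta$. By (3.1), $z_i=f_{ij}(z_j)+k_{ij}\theta_i\eta$, so that
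$$\sigma_i-\sigma_j=k_{ij}\,\theta_i\eta\,\partial_{z_i}.$$
Under $L\otimes T_C\cong L^{-1}$, this cocycle represents $\kappa(\partial_{\eta})$. That class is non-zero, because $\kappa$ is injective.

On the other hand, (2.4) gives $\sigma_i-\sigma_j=P_j-P_i$ for local differential operators $P_i:\mathcal O_C\to L$ with $P_i(1)=0$. If their maximal order $m$ were at least two, their symbols of order $m$ would glue to a non-zero section of $T_C^m\otimes L$, which is impossible. So the $P_i$ are local sections of $L\otimes T_C$, and the cocycle is a coboundary. This is a contradiction. ∎

## 4. Extension across a divisor

### 4.1. Meromorphic extension

The next lemma is a version of the pseudoconcavity phenomenon familiar from the theory of automorphic forms [AG]. We give a direct proof, since we do not assume that the divisor can be contracted.

**Lemma 4.1.** *Let $X$ be a complex manifold, $Y$ a closed smooth hypersurface with normal bundle $N$, and $p:Y\to S$ a proper holomorphic submersion whose fibres are connected curves. Let $C$ be a fibre such that $\deg N|_C<0$, and $W$ a holomorphic vector bundle on $X$. Then every holomorphic section $w$ of $W$ over $X\setminus Y$ is meromorphic on a neighbourhood of $C$.*

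*Proof.* We may assume that $S$ is open in $\mathbb C^e$ and $C=p^{-1}(0)$. Let $\tau$ be the canonical section of $\mathcal O_X(Y)$. Choose Hermitian metrics on $W$ and $\mathcal O_X(Y)$ such that the restriction of the latter to $C$ has negative curvature. Choose a smooth map $b:X\to\mathbb C^e$ extending $p$. Inside a fixed relatively compact neighbourhood of $C$, consider the sets
$$\Omega_a=\{|b|\leqslant a,\ |\tau|\leqslant a\}.$$
For small $a>0$, they are compact and form a basis of neighbourhoods of $C$.

Cover $C$ by finitely many charts $(z,s,t)$ over which $W$ is trivial, such that $Y=\{t=0\}$ and $p=s$ on $Y$. Choose relatively compact open subsets of these charts which still cover $C$. For small $a$, they cover $\Omega_a$. In each chart,
$$\log|\tau|=\log|t|+u(z,s,t),\qquad b=s+O(|t|),$$
where $u$ is smooth. By the curvature assumption, $u_{z\bar z}\geqslant2c$ near $C$, for some constant $c>0$.

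Let $x=(z,s,t)\in\Omega_a\setminus Y$ lie in one of the smaller charts. Consider the holomorphic disc
$$\Delta_x(\zeta)=\bigl(z+\zeta,\ s,\ t\exp(-2u_z\zeta-u_{zz}\zeta^2)\bigr),\qquad|\zeta|\leqslant\rho,$$
where the derivatives of $u$ are evaluated at $(z,s,0)$. For small $\rho$ and $a$, it lies in the larger chart, and it avoids $Y$. By Taylor's formula, uniformly in $x$,
$$\log|\tau(\Delta_x(\zeta))|-\log|\tau(x)|=u_{z\bar z}|\zeta|^2+O(|\zeta|^3)+O(|t|).$$
Fix first $\rho$ and then $a$ so small that the right hand side is at least $c\rho^2$ for $|\zeta|=\rho$. Put $\lambda=\exp(c\rho^2)>1$.

Apply the maximum principle to $w\circ\Delta_x$ in the given trivialisation. We obtain a constant $A>1$ such that for each $x\in\Omega_a\setminus Y$, some point $x'$ on the boundary of $\Delta_x$ satisfies
$$\lambda|\tau(x)|\leqslant|\tau(x')|\leqslant A|\tau(x)|,\qquad|b(x')-b(x)|\leqslant A|\tau(x)|,\qquad|w(x)|\leqslant A|w(x')|.\tag{4.1}$$

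Choose $\varepsilon>0$ with $A\varepsilon/(1-\lambda^{-1})\leqslant a/2$. Let $x_0\in\Omega_{a/2}$ satisfy $0<|\tau(x_0)|<\varepsilon$, and define $x_{l+1}=x_l'$ as long as $|\tau(x_l)|<\varepsilon$. At each such step, (4.1) gives
$$\sum_{i\leqslant l}|\tau(x_i)|\leqslant\frac{\varepsilon}{1-\lambda^{-1}} .$$
Hence $|b(x_{l+1})|\leqslant a$ and $|\tau(x_{l+1})|\leqslant a$, so the sequence stays in $\Omega_a\setminus Y$.

After at most $1+\log(\varepsilon/|\tau(x_0)|)/\log\lambda$ steps, it reaches the compact set $\Omega_a\cap\{|\tau|\geqslant\varepsilon\}$, on which $w$ is bounded. Therefore
$$|w(x_0)|\leqslant\mathrm{const}\cdot|\tau(x_0)|^{-\log A/\log\lambda}.$$
By Riemann's extension theorem, $\tau^kw$ is holomorphic near $C$ for large $k$. ∎

The lemma also applies to sections of an affine bundle modelled on $W$. Indeed, such a bundle is the preimage of $1$ in an extension of $\mathcal O_X$ by $W$.

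### 4.2. Extension and restriction of liftings

**Proposition 4.2.** *Let $\mathcal Y\subset\mathcal X$ be a closed subsupermanifold of codimension $1|0$, and $p:\mathcal Y\to\mathcal S$ a family of super Riemann surfaces of genus two. Assume that the odd Kodaira–Spencer map is everywhere surjective, and that the normal bundle $N$ of $Y$ in $X$ has negative degree on the fibres. If $\mathcal X\setminus\mathcal Y$ has a lifting, then so does some neighbourhood in $\mathcal Y$ of any given fibre $C$.*

*Proof.* We shrink $X$ around $C$ whenever necessary, always such that $X$ is connected and $Y$ is the preimage of a ball in $S$. Then $X\setminus Y$ is connected. Note that $F_{\mathcal Y}=F_{\mathcal X}|_Y$, since the odd codimension is zero.

On any fibre $C'$, the bundle $T_X$ has a filtration whose quotients are $T_{C'}$, trivial line bundles, and $N$. All of these have degree $\leqslant0$. Let $\mathcal D^k$ be the bundle of scalar differential operators of order $\leqslant k$ on $X$. It is filtered with quotients $S^mT_X$. It follows that for $j\geqslant1$, the bundles $\mathcal D^k\otimes N^j$ and $S^mT_Y\otimes N^j$ are negatively filtered on every fibre. By Lemma 3.2(2), if $G$ is either $\mathcal O_X$ or $\Lambda^2F_{\mathcal X}$, then
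$$H^0(Y,G\otimes\mathcal D^k\otimes N^j)=0,\qquad H^0(Y,G\otimes S^mT_Y\otimes N^j)=0\tag{4.2}$$
for all $k,m\geqslant0$ and $j\geqslant1$.

Let $\sigma$ be a lifting on $\mathcal X\setminus\mathcal Y$, and write it in the form (2.3), using charts of $\mathcal X$. Let $k$ bound the orders of $Q$ and of the $P_i$.

The reduction $Q$ is a section of $\mathcal D^k$ over $X\setminus Y$. By Lemma 4.1, we may assume that it is meromorphic. If it had a pole of order $j\geqslant1$, its leading coefficient would be a non-zero section of $\mathcal D^k\otimes N^j$ over $Y$, contradicting (4.2). So $Q$ is holomorphic on $X$.

Consequently, the cocycle $(\sigma_i-\sigma_j)\circ Q$ in (2.4) is holomorphic across $Y$. It defines an affine bundle on $X$ modelled on $\Lambda^2F_{\mathcal X}\otimes\mathcal D^k$, and the $P_i$ form a section of it over $X\setminus Y$. By Lemma 4.1, we may assume that the $P_i$ are meromorphic, with poles of bounded order. Their polar parts agree on overlaps. Hence the leading coefficients of a pole would again glue to a section excluded by (4.2). Thus $\sigma$ extends to a lifting on $\mathcal X$.

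Finally, apply Lemma 2.6 to $\mathcal Y\subset\mathcal X$. If $\delta_{\mathcal Y}\neq0$, we obtain a non-zero differential operator on $Y$ from $N^{-j}$ to $\mathcal O_Y$ or to $\Lambda^2F_{\mathcal Y}$, for some $j\geqslant1$. Its symbol contradicts the second equation in (4.2). So $\delta_{\mathcal Y}=0$, and $\sigma$ induces a lifting on $\mathcal Y$. ∎

## 5. Supermoduli spaces

Throughout this section, $2g-2+n+2r>0$.

### 5.1. Tails of genus two

**5.1.** We need the following facts about the compactification by stable supercurves. The construction goes back to Deligne [D]. It is carried out, with both kinds of punctures, in [FKP1] and [MZ]; see also [W1, §6].

(a) Stable supercurves form a smooth and proper Deligne–Mumford superstack $\overline{\mathfrak M}_{g,n,2r}$ of dimension $3g-3+n+2r\,|\,2g-2+n+r$. The open substack $\mathfrak M_{g,n,2r}$ is the complement of a divisor. Passing to the underlying pointed curve maps the reduced stack to $\overline M_{g,n+2r}$, with finite fibres over $M_{g,n+2r}$.

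(b) Let a stable supercurve be obtained by joining two smooth punctured supercurves at a Neveu–Schwarz puncture of each. The base of its universal deformation has an even coordinate $t$ such that near the node, the family is given by
$$z_1z_2=-t^2,\qquad z_1\theta_2=t\theta_1,\qquad z_2\theta_1=-t\theta_2,\qquad\theta_1\theta_2=0.\tag{5.1}$$
Gluing identifies the product of the bases of the universal deformations of the two punctured components with the subsupermanifold $\{t=0\}$.

**Proposition 5.2.** *Let $g\geqslant2$ and $(g,n,r)\neq(2,0,0)$, and let $\mathfrak M$ be a connected component of $\mathfrak M_{g,n,2r}$. Then there exist a connected supermanifold $\mathcal U$ which has no lifting, and an étale morphism $\mathcal U\to\mathfrak M$. They may be chosen such that the first homology groups of the underlying closed surfaces form a constant local system on $U$.*

*Proof.* If $(g,n,r)=(2,1,0)$, let $\mathcal U$ be the total space of a Kuranishi family over a ball, chosen to map to $\mathfrak M$, and apply Proposition 3.3.

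In all other cases, $2g+n+2r>5$. So there is a stable pointed curve $C\cup C'$ with a single node, where $C$ is smooth of genus two and unmarked, and $C'$ is smooth of genus $g-2$ and carries all the marked points.

By 5.1(a), the closure $\overline{\mathfrak M}$ of $\mathfrak M$ is a connected component of $\overline{\mathfrak M}_{g,n,2r}$, and its locus of smooth supercurves is $\mathfrak M$. Its image in the irreducible space $\overline M_{g,n+2r}$ is closed and of full dimension. Hence $\overline{\mathfrak M}$ contains a supercurve lying over $C\cup C'$. The node is of Neveu–Schwarz type: at a Ramond node $x$, the bundle $K_C(x)$, of odd degree, would have a square root.

Let $\mathcal Y_1\to\mathcal S_1$ be a Kuranishi family, over a ball, of the unpunctured component lying over $C$. Let $\mathcal S_2$ be a connected base of the universal deformation of the other component, with its punctures and the node marked, and let $o$ be its base point. Put
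$$\mathcal Y=\mathcal Y_1\times\mathcal S_2\longrightarrow\mathcal S=\mathcal S_1\times\mathcal S_2 .$$
This is a family of genus two whose odd Kodaira–Spencer map is everywhere surjective. We identify $C$ with its fibre $C\times\{o\}$. A point of $\mathcal Y_1$ specifies a surface of genus two together with a point of attachment. Thus gluing defines a morphism $\gamma:\mathcal Y\to\overline{\mathfrak M}$. By 5.1(b), it is an immersion of codimension $1|0$.

We thicken $\gamma$ to an étale morphism. Locally on $Y$, it lifts to closed embeddings into étale charts $\mathcal X_i$ of $\overline{\mathfrak M}$. On an overlap, the two lifts define a morphism to $\mathcal X_i\times_{\overline{\mathfrak M}}\mathcal X_j$. Both projections of this fibre product are étale. So this morphism extends uniquely to an isomorphism, over $\overline{\mathfrak M}$, between the germs of $\mathcal X_i$ and $\mathcal X_j$ along the overlap. By uniqueness, these isomorphisms satisfy the cocycle condition.

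Since $C$ is compact, finitely many charts suffice. After shrinking them and $S$, they glue to a connected supermanifold $\mathcal X$, étale over $\overline{\mathfrak M}$, which contains $\mathcal Y$ as a closed subsupermanifold of codimension $1|0$. By (5.1), we may assume that $\mathcal U=\mathcal X\setminus\mathcal Y$ maps to $\mathfrak M$.

The first equation in (5.1) shows that the boundary divisor of the stack $\overline M_{g,n+2r}$ pulls back to $2Y$. The normal bundle of that divisor is the tensor product of the tangent lines to the two branches at the node [ACG, Chapter XIII, §3]. Along $C$, the first of these is $T_C$, and the second is constant. Hence
$$N^2|_C\cong T_C,\qquad\deg N|_C=-1 ,\tag{5.2}$$
and the degree is the same on all fibres.

Suppose that $\mathcal U$ has a lifting. By Proposition 4.2, there is a lifting $\sigma$ on a neighbourhood of $C$ in $\mathcal Y_1\times\mathcal S_2$. Then
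$$h\longmapsto\sigma(h\otimes1)|_{\mathcal Y_1\times\{o\}}$$
is a lifting on a neighbourhood of $C$ in $\mathcal Y_1$. This contradicts Proposition 3.3.

The argument remains valid if $X$ is replaced by any smaller neighbourhood of $C$. We may therefore take $X$ to be a tubular neighbourhood of $C$. The stable curves parametrised by $X$ have only separating nodes, so their first homology groups form a local system on $X$. On $C$, it is constant with fibre $H_1(C)\oplus H_1(C')$. Hence it is constant on $X$, and on $U$. ∎

### 5.2. The classification

**Theorem 5.3.** *Let $\mathfrak M$ be a connected component of $\mathfrak M_{g,n,2r}$. The following are equivalent:*

1. *$\mathfrak M$ is split.*
2. *$\mathfrak M$ is projected.*
3. *$\mathfrak M$ has a holomorphic fibre integration.*
4. *Either $g\leqslant1$, or $g=2$ and $n=r=0$.*

*In particular, neither component of the unpunctured supermoduli space is projected when $g\geqslant3$.*

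*Proof.* Clearly (1) implies (2), and (2) implies (3) by the remark following Definition 2.2.

Assume that (4) fails, and take $\mathcal U\to\mathfrak M$ as in Proposition 5.2. A holomorphic fibre integration on $\mathfrak M$ would pull back to $\mathcal U$. By Proposition 2.4, $\mathcal U$ would then have a lifting. So (3) implies (4).

The remaining implication is the standard one for affine spaces. Assume (4). The coarse moduli spaces of $M_{0,3}$, $M_{1,1}$ and $M_2$ are affine, the last by [Ig]. For $k\geqslant1$, the forgetful morphism $M_{g,k+1}\to M_{g,k}$ is affine, being the complement of a relatively ample divisor in the universal curve. Thus the coarse space of $M_{g,n+2r}$ is affine. By 5.1(a), the coarse space of the reduced stack $M$ of $\mathfrak M$ is finite over it, and hence Stein.

The stabilisers of $M$ are finite. It follows from Cartan's Theorem B that $H^1(M,V)=0$ for every vector bundle $V$ on $M$. The local splittings of $\mathfrak M$ which induce the identity on the associated graded sheaf form a torsor under a sheaf of groups. This sheaf has a finite filtration whose quotients are the vector bundles $T_M\otimes\Lambda^{2k}F$ and $F^*\otimes\Lambda^{2k+1}F$, $k\geqslant1$; see [G] and [DW, §2]. The torsor is therefore trivial, which proves (1). ∎

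The *Torelli cover* of $\mathfrak M$ is the unramified cover which parametrises, in addition, a symplectic basis of the first integral homology of the underlying closed surface.

**Corollary 5.4.** *Assume that condition (4) of Theorem 5.3 fails. Let $\mathfrak N$ be a non-empty finite unramified cover of $\mathfrak M$, or of a connected component of its Torelli cover. Then $\mathfrak N$ has no holomorphic fibre integration. In particular, it is not projected.*

*Proof.* The morphism $\mathcal U\to\mathfrak M$ of Proposition 5.2 lifts to every component of the Torelli cover, because the homology is constant on $U$. In either case, pulling back $\mathfrak N$ gives an unramified cover $\varphi:\mathcal U'\to\mathcal U$ of some finite degree $k\geqslant1$, where $\mathcal U'$ is étale over $\mathfrak N$.

A holomorphic fibre integration on $\mathfrak N$ would give a lifting $\sigma'$ on $\mathcal U'$. Let $\operatorname{tr}_\varphi$ denote summation over the sheets. Then $k^{-1}\operatorname{tr}_\varphi\circ\,\sigma'\circ\varphi^*$ is locally of the form (2.3) and maps $1$ to $1$. It is thus a lifting on $\mathcal U$, which is a contradiction. ∎

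**Remark 5.5.** The proof also locates the singularities which a fibre integration must have. If one is defined outside a closed subset of $\mathfrak M$, then the closure of this subset meets each of the curves $\gamma(C)$ in the proof of Proposition 5.2. This agrees with what is known in genus three. There, the projection defined by the super period matrix has poles on the hyperelliptic locus [W2], whose closure meets $\gamma(C)$ at the Weierstrass points of $C$.

The theorem concerns rules which apply to all Berezinians. It does not exclude holomorphic formulae for one particular section, such as the superstring measure.

**Remark 5.6.** The sign in (5.2) can be read off from a homogeneous supermanifold. Super Riemann surfaces are locally modelled on $\mathbb P^{1|1}=\mathrm{OSp}(1|2)/\mathcal B$, where $\mathcal B$ is a Borel subsupergroup. By [AH, §4.2], the Berezinian bundle of this space is associated with $\operatorname{Ber}((\mathfrak g/\mathfrak b)^*)$. The even and odd weights of $(\mathfrak g/\mathfrak b)^*$ are in the ratio $2:1$, so they do not cancel, and the model is not unimodular. Correspondingly, the relative Berezinian restricts on $C$ to $K_C\otimes L^{-1}=L$, of degree one. The parameter $t$ in (5.1) has the same weight under $(z_1,\theta_1)\mapsto(c^2z_1,c\theta_1)$, which accounts for $\deg N^{-1}|_C=1$.
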